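\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{definition}{\indent Definition}
\newtheorem{lemma}{\indent Lemma}
\newtheorem{corollary}{\indent Corollary}
\newtheorem{theorem}{\indent Theorem}
\newtheorem{proposition}{\indent Proposition}
\newenvironment{proof}{\textbf{Proof.}}{\hfill $\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title{Characters of an extended pre-Lie product and the length of Lie--Trotter--Suzuki formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the classical product formulas of order $p$ for $e^{t(A+B)}$, the number of factors grows exponentially with $p$.
We prove that this is not necessary: there are formulas of order $p$ with real coefficients and $p^{O(\log p/\log\log p)}$ factors.
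We also prove that more than $p^2/4$ factors are always needed.
We first write the exact exponential as a linear combination of short products,
and then convert this linear combination into a single product.
As a consequence, product formulas alone simulate a Hamiltonian within an error $\varepsilon$ at a cost which is quasi-polynomial in $\log(1/\varepsilon)$.
\end{abstract}

\tableofcontents

\section*{Introduction}

Product formulas, also called splitting methods, are a basic tool in geometric integration \cite{BCM,HLW,MQ} and in quantum simulation \cite{CSTWZ}.
Here is a brief description of these objects.
\begin{enumerate}
\item Let $A_1,\ldots,A_n$ be noncommuting indeterminates, $n\geq 2$. A \emph{product formula} of order $p$ and length $M$ is a congruence
\begin{align}\label{EQ1}
e^{\theta_1tA_{i_1}}\cdots e^{\theta_MtA_{i_M}}\equiv e^{t(A_1+\ldots+A_n)} \pmod{t^{p+1}},
\end{align}
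with $\theta_1,\ldots,\theta_M\in\R$. We denote by $M_n(p)$ the smallest possible length.
\item The Lie--Trotter formula $e^{tA_1}e^{tA_2}$ has order $1$. The Strang formula $e^{tA_1/2}e^{tA_2}e^{tA_1/2}$ has order $2$.
\item Formulas of any even order $p$ were given by Creutz and Gocksch, Suzuki and Yoshida \cite{CG,Suzuki,Yoshida}.
Each step of their recursions gains two orders and multiplies the length by a constant.
The triple jump uses $3^{p/2-1}$ Strang formulas, and Suzuki's fractal formula uses $5^{p/2-1}$.
\item For small $p$, much shorter formulas are found by solving the order conditions numerically; see the survey \cite{BCM}.
The number of these conditions is itself exponential in $p$.
\end{enumerate}
To the best of our knowledge, all the upper bounds known for $M_n(p)$ are exponential in $p$. Does the length have to grow exponentially?
We answer this question in the negative. By Corollary \ref{corupper} and Theorem \ref{theolower}, there is an absolute constant $C$ such that,
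for all $n\geq 2$ and $p\geq 16$:
\begin{align}\label{EQ2}
\frac{n}{2}\left(\left\lfloor\frac{(p+1)^2}{4}\right\rfloor+1\right)\leq M_n(p)\leq n\,p^{C\log p/\log\log p}.
\end{align}
We do not determine whether $M_n(p)$ is bounded by a polynomial in $p$.

The growth of the length governs the cost of a precise simulation. Let the $A_i$ be skew-adjoint operators with $\sum\|A_i\|\leq\tau$, and let $n$ be fixed.
With the best choice of the order, Suzuki's formulas approximate $e^{A_1+\ldots+A_n}$ within $\varepsilon$ by
$\tau\exp(O(\sqrt{\log(\tau/\varepsilon)}))$ exponentials \cite{BACS}. Our construction controls the coefficients as well as the length,
and Corollary \ref{corsim} lowers this bound to:
$$\tau\exp\left(O\left(\frac{(\log\log(\tau/\varepsilon))^2}{\log\log\log(\tau/\varepsilon)}\right)\right).$$
A logarithmic dependence on $1/\varepsilon$ is known for algorithms which use auxiliary qubits and controlled operations \cite{LC}.
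Here only the exponentials $e^{\theta A_i}$ are used, with coefficients that do not depend on the operators.

The closest earlier results allow sums as well as products. Extrapolation gives explicit Runge--Kutta methods of order $p$ with $O(p^2)$ stages \cite{KW};
see \cite{Stepanov,Zhang} for the minimal number of stages in small orders.
It also gives linear combinations of product formulas of polynomial size \cite{Chin,CW}, which can be made well conditioned \cite{LKW}.
The order of a product formula can be doubled by averaging over random corrections \cite{CBH} or by a linear combination of unitaries \cite{ZSJZ}.
We borrow from these works the extrapolation in the number of steps, the Chebyshev-like choice of these numbers,
and the observation that errors behave linearly up to twice their order. None of them gives a single product of the form (\ref{EQ1}).\\

The first section produces the linear identities that we need. They can be phrased in terms of the extension of a product from a space to its enveloping algebra,
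due to Oudom and Guin for pre-Lie algebras \cite{OG} and developed for post-Lie algebras by Ebrahimi-Fard, Lundervold and Munthe-Kaas \cite{ELM} and by Foissy \cite{Foissy}.
Only the associative case, made explicit in \cite[Sections 1.4 and 2.2]{Foissy}, appears here. It gives a second product $\blacktriangleleft$ on a polynomial ring,
whose characters take falling factorials as values on monomials.
Such factorials also occur in a linear form which kills the error of two consecutive steps (Proposition \ref{propform}),
and in the polynomial interpolation which underlies extrapolation (Proposition \ref{propinterp}).

In the second section, we write any linear form on polynomials of bounded degree which vanishes on constants
as a sum of evaluations at real points, with coefficients $\pm1$ (Proposition \ref{propmoments}).
This matters because a group offers inverses, but no real powers.

The formulas are built in the third section. A first construction passes from order $q$ to order $2q$ with $8q+1$ factors (Proposition \ref{propdouble}),
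which already gives the length $p^{O(\log p)}$. A second one multiplies the order by any integer $r$ (Proposition \ref{propmult})
and gives the upper bound in (\ref{EQ2}). Both apply to any consistent one-step method.
The last section proves the lower bound, by attaching a quadrature rule to a product formula.\\

\textbf{Notations.}
\begin{enumerate}
\item We write $[n]=\{1,\ldots,n\}$. The letter $\A$ stands for an arbitrary associative, unital $\R$-algebra.
\item A \emph{method} is a series $S(t)=1+tS_1+t^2S_2+\ldots\in\A[[t]]$. Its \emph{generator} is $H=S_1$.
It has \emph{order} $q$ if $S(t)\equiv e^{tH}\pmod{t^{q+1}}$. Any method has order $1$.
\item Linear forms on real polynomials are applied coefficientwise to polynomials with values in a vector space.
\end{enumerate}

\section{Characters of an extended product}

\subsection{Reminders}

An associative algebra is a pre-Lie algebra, that is, a post-Lie algebra whose bracket is zero.
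The following statement is the corresponding case of \cite{OG} and \cite[Sections 1.3 and 1.4]{Foissy}.

\begin{proposition}\label{propOG}
Let $(V,\triangleleft)$ be an associative $\R$-algebra, not necessarily unital. The symmetric algebra $\mathrm{Sym}(V)$ has an associative product $\blacktriangleleft$, with unit $1$, such that:
\begin{itemize}
\item For all $f\in \mathrm{Sym}(V)$ and $v\in V$, $f\blacktriangleleft v=fv+f\triangleleft v$,
where $f\mapsto f\triangleleft v$ is the derivation of $\mathrm{Sym}(V)$ extending $u\mapsto u\triangleleft v$.
\item The identity of $V$ extends to an isomorphism from the enveloping algebra of $V$, for the bracket $u\triangleleft v-v\triangleleft u$,
onto $(\mathrm{Sym}(V),\blacktriangleleft)$.
\end{itemize}
\end{proposition}

In particular, if $\triangleleft$ is commutative, any linear form on $V$ extends uniquely to a character of $(\mathrm{Sym}(V),\blacktriangleleft)$.

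\begin{definition}
Let $\eta\in\R$. We give $V=\mathrm{Vect}(x,y)$ the product defined by:
\begin{align*}
x\triangleleft x&=\eta x,&y\triangleleft y&=\eta y,&x\triangleleft y&=y\triangleleft x=0.
\end{align*}
We denote by $\chi_\eta$ the character of $(\R[x,y],\blacktriangleleft)$ such that $\chi_\eta(x)=\chi_\eta(y)=1$.
\end{definition}

\begin{lemma}\label{lemchi}
\begin{enumerate}
\item For all $a,b\geq 0$, $\displaystyle\chi_\eta(x^ay^b)=\prod_{i=0}^{a-1}(1-i\eta)\prod_{j=0}^{b-1}(1-j\eta)$.
\item If $f$ is homogeneous of degree $d$, then $\chi_\eta((x+y)f)=(2-d\eta)\chi_\eta(f)$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $f=x^ay^b$. Then $f\blacktriangleleft x=xf+a\eta f$. Applying $\chi_\eta$, we get $\chi_\eta(xf)=(1-a\eta)\chi_\eta(f)$.
In the same way, $\chi_\eta(yf)=(1-b\eta)\chi_\eta(f)$. The first point follows by induction, and the second by adding these two equalities. \end{proof}

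\subsection{Two linear identities}

\begin{proposition}\label{propform}
Let $q\geq 1$. There is a linear form $\varphi$ on the polynomials of $\R[x]$ of degree $\leq 2q$ such that:
\begin{enumerate}
\item $\varphi(1)=1$, and $0\leq\varphi(x^a)\leq 2^{-a}$ for all $a\in[2q]$.
\item $\varphi(x^a(1-x)^b)=0$ if $a+b\leq 2q$ and $\max(a,b)>q$.
\end{enumerate}
\end{proposition}

\begin{proof} If $f\in\R[x,y]$ is homogeneous of degree $d\leq 2q$, we put:
$$\varphi(f)=\chi_{1/q}(f)\prod_{i=0}^{d-1}\left(2-\frac{i}{q}\right)^{-1},$$
and we extend $\varphi$ by linearity. By Lemma \ref{lemchi}-2, $\varphi((x+y-1)g)=0$ if $\deg g\leq 2q-1$.
Hence $\varphi(x^a(1-x)^b)=\varphi(x^ay^b)$ if $a+b\leq 2q$. By Lemma \ref{lemchi}-1, this is zero if $a>q$ or $b>q$. Finally, if $a\leq q$:
$$\varphi(x^a)=\prod_{i=0}^{a-1}\frac{q-i}{2q-i},$$
and each factor lies in $[0,1/2]$. We restrict $\varphi$ to $\R[x]$. \end{proof}

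\textbf{Remark.} The number $\varphi(x^ay^b)$ is the probability of drawing a given word with $a$ letters $x$ and $b$ letters $y$,
without replacement, from an urn containing $q$ copies of each letter.\\

Let $\mathcal{P}$ be the space of series $\sum_{m\geq 1}t^mu_m(\eta)$, where $u_m\in\A[\eta]$ has degree $\leq m-1$.
It is stable under products. So $1+\mathcal{P}$ is a group, and $\log(1+\mathcal{P})\subseteq\mathcal{P}$.
The next result is a formal version of the classical expansion used in extrapolation.

\begin{proposition}\label{propinterp}
Let $S$ be a method with generator $H$. There exists $G\in 1+\mathcal{P}$ such that $G(0)=e^{tH}$ and $G(1/\nu)=S(t/\nu)^\nu$ for all integers $\nu\geq 1$.
\end{proposition}

\begin{proof} We put:
\begin{align*}
X(\eta)&=\sum_{m\geq 1}\eta^{m-1}t^mS_m,&G(\eta)&=\sum_{j\geq 0}\frac{\chi_\eta(x^j)}{j!}X(\eta)^j.
\end{align*}
For $j\geq 1$, $\chi_\eta(x^j)$ has degree $j-1$ in $\eta$, and the coefficient of $t^m$ in $X(\eta)^j$ has degree at most $m-j$. So $G\in1+\mathcal{P}$.
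As $\chi_0(x^j)=1$ and $X(0)=tH$, $G(0)=e^{tH}$. If $\eta=1/\nu$, then $\chi_\eta(x^j)/j!=\binom{\nu}{j}\nu^{-j}$ and $X(\eta)/\nu=S(t/\nu)-1$.
The binomial formula gives $G(1/\nu)=S(t/\nu)^\nu$. \end{proof}

We shall evaluate $G$ at $0$ with bounded weights. The following lemma is a simple variant of the choice made in \cite{LKW}.

\begin{lemma}\label{lemweights}
Let $p\geq 1$. There are integers $\nu_1,\ldots,\nu_p\in[2p^4]$ and real numbers $b_1,\ldots,b_p\in[-4,4]$ such that,
for any polynomial $v$ of degree $\leq p-1$:
$$v(0)=\sum_{i=1}^pb_i\,v(1/\nu_i).$$
\end{lemma}

\begin{proof} Let $\nu_i=\lceil 2p^4/i^2\rceil$. Then $\nu_i=(2p^4/i^2)(1+\delta_i)$, with $0\leq\delta_i\leq 1/(2p^2)$.
So $\nu_j/\nu_i=(i^2/j^2)(1+\delta_{i,j})$, with $|\delta_{i,j}|\leq 1/(2p^2)$. If $j\neq i$, then $i^2/|j^2-i^2|\leq p$, hence:
$$\left|1-\frac{\nu_j}{\nu_i}\right|\geq\left(1-\frac{1}{2p}\right)\left|1-\frac{i^2}{j^2}\right|>0.$$
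The $\nu_i$ are therefore distinct, and Lagrange interpolation gives the formula, with $b_i=\prod_{j\neq i}(1-\nu_j/\nu_i)^{-1}$.
As $(1-1/(2p))^{p-1}\geq 1/2$:
$$|b_i|\leq 2\prod_{j\neq i}\frac{j^2}{|j^2-i^2|}=\frac{4\,(p!)^2}{(p-i)!\,(p+i)!}\leq 4.$$
This is the required bound. \end{proof}

\section{A signed moment problem}

Prescribing differences of power sums is a finite version of Markov's moment problem, and its translation in terms of a quotient of polynomials is classical;
see \cite{GR}. We need real solutions for data which satisfy no positivity condition.

\begin{proposition}\label{propmoments}
Let $d\geq 1$, $\kappa>0$ and $\mu_1,\ldots,\mu_d\in\R$, with $|\mu_a|\leq\kappa^a$ for all $a$.
There exist real numbers $\alpha_1,\ldots,\alpha_d,\beta_1,\ldots,\beta_d\in[-4\kappa d,4\kappa d]$ such that:
$$\forall a\in[d],\quad\sum_{j=1}^d\left(\alpha_j^a-\beta_j^a\right)=\mu_a.$$
\end{proposition}

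\begin{proof} Replacing $\mu_a$ by $\mu_a/(4\kappa d)^a$, we can assume that $\kappa=1/(4d)$. We denote by $\|\cdot\|$ the supremum norm on $[-1,1]$.\\

\textit{First step.} For a real polynomial $f$, let $Df=(f(z)-f(0))/z$. If $\deg f\leq d$, Bernstein's inequality states that
$|f'(z)|\leq d\|f\|/\sqrt{1-z^2}$ on $(-1,1)$. By integration:
$$|f(z)-f(0)|\leq d\|f\|\arcsin|z|\leq 2d\|f\|\,|z|.$$
So $\|Df\|\leq 2d\|f\|$.\\

\textit{Second step.} We put:
$$F(u)=\exp\left(-\sum_{a=1}^d\frac{\mu_a}{a}u^a\right)=\sum_{a\geq 0}F_au^a.$$
This series is majorized by $\exp(\sum_{a\geq1}\kappa^au^a/a)=(1-\kappa u)^{-1}$, so $|F_a|\leq\kappa^a$.
Let $Q$ be the Chebyshev polynomial of degree $d$, defined by $Q(\cos\vartheta)=\cos(d\vartheta)$, and let:
$$P=\sum_{a=0}^dF_aD^aQ.$$
Then $P$ and $Q$ have the same degree and the same leading coefficient. By the first step:
$$\|P-Q\|\leq\sum_{a=1}^d(2d\kappa)^a=\sum_{a=1}^d2^{-a}<1.$$
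As $Q(\cos(j\pi/d))=(-1)^j$ for $0\leq j\leq d$, the signs of $P$ alternate at these $d+1$ points.
So $P$ has $d$ real roots $\alpha_1,\ldots,\alpha_d$ in $[-1,1]$. Let $\beta_1,\ldots,\beta_d\in[-1,1]$ be the roots of $Q$.\\

\textit{Third step.} The polynomial part of $z^{-a}Q(z)$ is $D^aQ$. So $Q(z)F(1/z)=P(z)+O(1/z)$, as Laurent series in $1/z$.
We divide by $Q$ and put $u=1/z$:
$$\prod_{j=1}^d\frac{1-\alpha_ju}{1-\beta_ju}\equiv F(u)\pmod{u^{d+1}}.$$
It remains to compare the coefficients of $u^a$ in the logarithms of the two sides. \end{proof}

\section{A family of composition schemes}

\subsection{Definition}

\begin{definition}
\begin{enumerate}
\item A \emph{scheme} is a finite sequence $w=((\lambda_1,e_1),\ldots,(\lambda_N,e_N))$, with $\lambda_i\in\R$ and $e_i\in\{-1,1\}$.
Its \emph{length} is $|w|=N$ and its \emph{size} is $\|w\|=|\lambda_1|+\ldots+|\lambda_N|$. For any method $S$, we put:
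$$w[S](t)=S(\lambda_1t)^{e_1}\cdots S(\lambda_Nt)^{e_N}.$$
\item Let $1\leq q\leq p$. The scheme $w$ has \emph{type} $(q,p)$ if, for any algebra $\A$ and any method $S$ of order $q$ with generator $H$:
$$w[S](t)\equiv e^{tH}\pmod{t^{p+1}}.$$
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemcomp}
For any schemes $w$ and $w'$, there is a scheme $w'\circ w$, of length $|w'|\,|w|$ and size $\|w'\|\,\|w\|$,
such that $(w'\circ w)[S]=w'[w[S]]$ for any method $S$. If $w$ has type $(q,p)$ and $w'$ has type $(p,p')$, then $w'\circ w$ has type $(q,p')$.
\end{lemma}

\begin{proof} We expand each factor $w[S](\lambda't)^{\pm1}$; for the exponent $-1$, the order of the factors is reversed and their exponents change sign.
If $S$ has order $q$, then $w[S]$ is a method of order $p$ with the same generator, which gives the last assertion. \end{proof}

\subsection{Doubling the order}

\begin{proposition}\label{propdouble}
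For all $q\geq 1$, there is a scheme of type $(q,2q)$ and length $8q+1$.
\end{proposition}

\begin{proof} Let $\varphi$ be the form of Proposition \ref{propform}. We apply Proposition \ref{propmoments} with $d=2q$, $\kappa=1/2$ and $\mu_a=\varphi(x^a)$.
As $\varphi(1)=1$, for any polynomial $f$ of degree $\leq 2q$:
\begin{align}\label{EQ3}
\varphi(f)=f(0)+\sum_{j=1}^{2q}\left(f(\alpha_j)-f(\beta_j)\right).
\end{align}
Let $S(t)=e^{tH}+E(t)$ be a method of order $q$. We work in $\B=\A[t]/(t^{2q+1})$. The ideal $I=t^{q+1}\B$ contains $E(t)$, and $I^2=0$.
We put $U=e^{tH}$ and $W(x)=S(xt)S((1-x)t)$. Then $W(x)=U+R(x)$, where:
$$R(x)=E(xt)e^{(1-x)tH}+e^{xtH}E((1-x)t).$$
This is a sum of terms $x^a(1-x)^b$, with coefficients in $I$, such that $a+b\leq 2q$ and $\max(a,b)>q$. So $\varphi(R)=0$.

For all $u_1,u_2,u_3\in I$:
\begin{align*}
(U+u_1)(U+u_2)^{-1}(U+u_3)&=(U+u_1)(U^{-1}-U^{-1}u_2U^{-1})(U+u_3)\\
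&=U+u_1-u_2+u_3.
\end{align*}
We use this equality $2q$ times, and then (\ref{EQ3}):
\begin{align*}
W(0)\,W(\beta_1)^{-1}W(\alpha_1)\cdots W(\be_{2q})^{-1}W(\alpha_{2q})&=U+\varphi(R)=U.
\end{align*}
As $W(0)=S(t)$, the left side is $w[S]$ for a scheme $w$ of length $8q+1$, which does not depend on $S$. \end{proof}

\begin{corollary}
For all $k\geq 1$, there is a scheme of type $(1,2^k)$ and length at most $2\cdot 2^{k(k+5)/2}$.
\end{corollary}

\begin{proof} Lemma \ref{lemcomp} gives the length $\prod_{i=0}^{k-1}(2^{i+3}+1)\leq e^{1/4}\,2^{k(k+5)/2}$. \end{proof}

\textbf{Examples.}
\begin{enumerate}
\item If $q=1$, then $\varphi(x)=1/2$ and $\varphi(x^2)=0$. A single pair $\alpha=1/4$, $\beta=-1/4$ is enough, and the following method has order $2$:
$$S(t)\,S(5t/4)^{-1}S(-t/4)^{-1}S(t/4)\,S(3t/4).$$
\item Here are the numbers of Strang formulas used by the triple jump, and by Proposition \ref{propdouble} applied repeatedly to the triple jump of order $8$:
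$$\begin{array}{c|c|c|c|c}
\mbox{order}&8&16&32&64\\
\hline \mbox{triple jump}&27&2\,187&14\,348\,907&3^{31}>6\cdot10^{14}\\
\hline \mbox{doubling}&27&1\,755&226\,395&58\,183\,515
\end{array}$$
\end{enumerate}

\subsection{Multiplying the order}

To multiply the order by $r$, we have to work with an ideal $I$ such that $I^r=0$. The group $1+I$ is no longer abelian,
so we need an auxiliary product formula inside it. The elements that we can build in this group are only available with integer exponents,
which is why the auxiliary formula must have integer coefficients.

\begin{lemma}\label{leminteger}
Let $r\geq 1$. There are an integer $c_r\geq 1$ and a scheme $z_r$, whose $\lambda_i$ are positive integers,
such that $\|z_r\|\leq 2^{r^2}$ and, for any method $S$ with generator $H$:
$$z_r[S](t)\equiv e^{c_rtH}\pmod{t^{r+1}}.$$
\end{lemma}

\begin{proof} We take $z_1[S]=S$ and $c_1=1$. Let $r\geq 2$ and $T=z_{r-1}[S]$. There exists $E\in\A$ such that
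$T(t)\equiv e^{c_{r-1}tH}+t^rE\pmod{t^{r+1}}$. We define $z_r[S](t)=T(t)^{2^r}T(2t)^{-1}$. Then:
$$z_r[S](t)\equiv e^{(2^r-2)c_{r-1}tH}+(2^r-2^r)t^rE\pmod{t^{r+1}}.$$
So we take $c_r=(2^r-2)c_{r-1}$. Moreover, $\|z_r\|=(2^r+2)\|z_{r-1}\|\leq 2^{2r-1}2^{(r-1)^2}=2^{r^2}$. \end{proof}

\begin{proposition}\label{propmult}
Let $q\geq 1$, $r\geq 2$ and $p=rq$. There is a scheme of type $(q,p)$ whose length and size are at most $9p^62^{r^2}$.
\end{proposition}

\begin{proof} Let $\nu_i$ and $b_i$ be as in Lemma \ref{lemweights}. For each $i\in[p]$, we apply Proposition \ref{propmoments} with $d=p$, $\kappa=4$
and $\mu_1=\ldots=\mu_p=b_i/c_r$. We obtain real numbers $\alpha_{i,j},\beta_{i,j}\in[-16p,16p]$ such that, for any polynomial $f$ of degree $\leq p$:
\begin{align}\label{EQ4}
c_r\sum_{j=1}^p\left(f(\alpha_{i,j})-f(\beta_{i,j})\right)=b_i\left(f(1)-f(0)\right).
\end{align}
All these numbers depend only on $p$ and $r$. Let $S$ be a method of order $q$, with generator $H$.
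We work in $\B=\A[t]/(t^{p+1})$ and put $I=t^{q+1}\B$, so that $I^r=0$.\\

\textit{First step.} We write the logarithm of the error of $S$ as a sum of logarithms of short products. For $i\in[p]$ and $x\in\R$, let:
$$P_i(x)=S(t)^{-1}S((1-x)t)\,S(xt/\nu_i)^{\nu_i}.$$
As $S$ has order $q$, $P_i(x)\in1+I$. Let $u_i(x)=\log P_i(x)\in I$. The coefficient of $t^m$ in $P_i(x)$, and so in $u_i(x)$,
is a polynomial in $x$ of degree $\leq m$. Hence $u_i$ is a polynomial of degree $\leq p$. Moreover, $u_i(0)=0$.

Let $G$ be given by Proposition \ref{propinterp}. The series $\log(S(t)^{-1}G(\eta))$ belongs to $\mathcal{P}$,
so its image $v(\eta)$ in $\B[\eta]$ has degree $\leq p-1$. We have $v(1/\nu_i)=u_i(1)$ and $v(0)=\log(S(t)^{-1}e^{tH})$.
By Lemma \ref{lemweights} and (\ref{EQ4}):
$$\log(S(t)^{-1}e^{tH})=\sum_{i=1}^pb_iu_i(1)=c_r\sum_{i,j=1}^p\left(u_i(\alpha_{i,j})-u_i(\beta_{i,j})\right).$$
Let $K=2p^2$, and let $Y_1,\ldots,Y_K\in I$ be the elements $u_i(\alpha_{i,j})$ and $-u_i(\beta_{i,j})$, listed in a fixed order. Then:
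\begin{align}\label{EQ5}
S(t)\exp(c_r(Y_1+\ldots+Y_K))=e^{tH}.
\end{align}
Each $e^{Y_l}$ is of the form $P_i(x)^{\pm1}$, with $|x|\leq 16p$. It is therefore obtained from $S$ by a scheme of length at most $2p^4+2$
and size $1+|1-x|+|x|\leq 34p$.\\

\textit{Second step.} We turn the sum in (\ref{EQ5}) into a product. Let $s$ be a new indeterminate and let:
$$Q(s)=e^{sY_1}\cdots e^{sY_K}.$$
This is a method over the algebra $\B$, with generator $Y_1+\ldots+Y_K$. By Lemma \ref{leminteger}:
$$z_r[Q](s)\equiv\exp(c_rs(Y_1+\ldots+Y_K))\pmod{s^{r+1}}.$$
On both sides, and in each factor $Q(\lambda s)^{\pm1}$, the coefficient of $s^m$ belongs to $I^m$.
As $I^r=0$, all these series are polynomials in $s$ of degree $<r$. So the congruence is an equality, which we can evaluate at $s=1$.
If $z_r=((\lambda_1,e_1),\ldots,(\lambda_N,e_N))$, we deduce from (\ref{EQ5}) that, in $\B$:
\begin{align}\label{EQ6}
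S(t)\,Q(\lambda_1)^{e_1}\cdots Q(\lambda_N)^{e_N}=e^{tH}.
\end{align}

\textit{Third step.} If $\lambda$ is a positive integer, $Q(\lambda)=(e^{Y_1})^\lambda\cdots(e^{Y_K})^\lambda$ is a product of $\lambda K$ elements $e^{Y_l}$.
So the left side of (\ref{EQ6}) is $w[S]$, for a scheme $w$ which does not depend on $S$. As $p\geq 2$:
\begin{align*}
|w|&\leq 1+2p^2(2p^4+2)\|z_r\|\leq 9p^62^{r^2},\\
\|w\|&\leq 1+68p^3\|z_r\|\leq 9p^62^{r^2}.
\end{align*}
By (\ref{EQ6}), $w$ has type $(q,p)$. \end{proof}

\begin{theorem}\label{theoupper}
There is an absolute constant $C>0$ such that, for all $p\geq 16$, there exists a scheme of type $(1,p)$ whose length and size are at most:
$$L(p)=p^{C\log p/\log\log p}.$$
\end{theorem}

\begin{proof} Let $r=\lfloor\sqrt{\log_2p}\rfloor\geq 2$ and $k=\lceil\log p/\log r\rceil$. Then $p\leq r^k\leq rp$, $2^{r^2}\leq p$ and $9r^6\leq p^3$.
For each $i\in[k]$, Proposition \ref{propmult} gives a scheme of type $(r^{i-1},r^i)$ whose length and size are at most $9(rp)^6p\leq p^{10}$.
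By Lemma \ref{lemcomp}, their composite has type $(1,r^k)$, hence type $(1,p)$, and its length and size are at most $p^{10k}$.
Finally, $k=O(\log p/\log\log p)$. \end{proof}

\subsection{Product formulas, integrators and simulation}

\begin{corollary}\label{corupper}
For all $n\geq 2$ and $p\geq 16$, $M_n(p)\leq nL(p)$. The formula can be chosen so that, for each $i\in[n]$,
the absolute values of the coefficients attached to $A_i$ have sum at most $L(p)$.
\end{corollary}

\begin{proof} We apply Theorem \ref{theoupper} to $S(t)=e^{tA_1}\cdots e^{tA_n}$.
Each $S(\lambda t)^{\pm1}$ is a product of the $n$ exponentials $e^{\pm\lambda tA_i}$. \end{proof}

\begin{corollary}
Let $f$ be a smooth vector field on a manifold. Let $\Phi_t$ be a smooth family of local diffeomorphisms,
with $\Phi_0=\mathrm{Id}$ and $\partial_t\Phi_t|_{t=0}=f$. For all $p\geq 16$, a composite of at most $L(p)$ maps $\Phi_{\lambda t}^{\pm1}$
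agrees with the flow of $f$ up to $O(t^{p+1})$. The coefficients and exponents depend only on $p$.
\end{corollary}

\begin{proof} The Taylor expansion in $t$ of $g\mapsto g\circ\Phi_t$ is a method $S$ over the algebra of linear operators on smooth functions.
Its generator is the derivation $H$ defined by $f$, and the flow of $f$ gives in the same way the series $e^{tH}$.
The map $\Phi_{\lambda_Nt}^{e_N}\circ\cdots\circ\Phi_{\lambda_1t}^{e_1}$ gives $w[S]$.
We conclude with Theorem \ref{theoupper}, taking local coordinates for $g$. \end{proof}

If $\Phi_t$ preserves a symplectic form or a volume form, so does this composite.

\begin{corollary}\label{corsim}
There is an absolute constant $p_0$ with the following property. Let $\tau\geq 1$, $0<\varepsilon<1$
and $p=\max(p_0,\lceil\log_2(\tau/\varepsilon)\rceil)$. Let $A_1,\ldots,A_n$ be bounded skew-adjoint operators on a Hilbert space, with $\sum\|A_i\|\leq\tau$.
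There is a product of at most $2n\tau L(p)^2$ operators $e^{\theta A_i}$, $\theta\in\R$, whose distance to $e^{A_1+\ldots+A_n}$ in operator norm is at most $\varepsilon$.
Its indices and coefficients depend only on $n$, $\tau$ and $\varepsilon$.
\end{corollary}

\begin{proof} We choose $p_0\geq 16$ such that $8L(p)2^p\leq(p+1)!$ for all $p\geq p_0$. We put $L=L(p)$, $H=A_1+\ldots+A_n$ and $m=\lceil L\tau\rceil\leq 2L\tau$.
Let $\Psi(t)$ be the product given by Corollary \ref{corupper}.
The coefficients of $t^j$ in the entire functions $\Psi(t)$ and $e^{tH}$ have norm at most $(L\tau)^j/j!$, and they are equal if $j\leq p$. So:
$$\|\Psi(1/m)-e^{H/m}\|\leq 2\sum_{j>p}\frac{1}{j!}\leq\frac{4}{(p+1)!}.$$
Both operators are unitary, hence:
$$\|\Psi(1/m)^m-e^H\|\leq\frac{4m}{(p+1)!}\leq\frac{8L\tau}{(p+1)!}\leq\tau2^{-p}\leq\varepsilon.$$
The product $\Psi(1/m)^m$ has at most $nLm\leq 2n\tau L^2$ factors. \end{proof}

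\textbf{Remark.} These bounds are asymptotic. The constants are large, and we claim no gain at the precisions used in practice.

\section{A lower bound}

In this section, the coefficients $\theta_j$ in (\ref{EQ1}) may be complex.

\subsection{Quadrature rule of a product formula}

\begin{lemma}\label{lemquad}
Let us assume that (\ref{EQ1}) holds, with $n=2$ and $p\geq 1$. There are a set $Z\subseteq\{(x,y)\in\C^2\mid x\neq y\}$, with $|Z|\leq M-1$,
and scalars $(\omega_z)_{z\in Z}$, such that for all $g\in\C[x,y]$ of degree $\leq p-1$:
\begin{align}\label{EQ7}
\sum_{z\in Z}\omega_zg(z)=\int_0^1g(s,s)\,ds.
\end{align}
\end{lemma}

\begin{proof} Let $(\epsilon_1,\epsilon_2)$ be the canonical basis of $\C^2$. We put $z_0=(0,0)$ and $z_j=z_{j-1}+\theta_j\epsilon_{i_j}$.
The terms of degree $1$ in (\ref{EQ1}) give $z_M=(1,1)$. For $u,v\in\C$, with $u\neq 0$ and $u+v\neq 0$, we substitute:
\begin{align*}
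A_1&=\begin{pmatrix}u&1\\0&0\end{pmatrix},&A_2&=\begin{pmatrix}v&0\\0&0\end{pmatrix}.
\end{align*}
Let $\ell(x,y)=ux+vy$. The upper right entries in (\ref{EQ1}), multiplied by $u$, give:
$$\sum_{j,\;i_j=1}\left(e^{t\ell(z_j)}-e^{t\ell(z_{j-1})}\right)\equiv\frac{u}{u+v}\left(e^{t(u+v)}-1\right)\pmod{t^{p+1}}.$$
Comparing the coefficients of $t^m$, we obtain, for $f=\ell^m$ and $0\leq m\leq p$:
$$\sum_{j,\;i_j=1}\left(f(z_j)-f(z_{j-1})\right)=\int_0^1\frac{\partial f}{\partial x}(s,s)\,ds.$$
These powers of linear forms span the polynomials of degree $\leq p$, so the equality holds for $f=(x-y)g$.
Its right side is then that of (\ref{EQ7}). On the left side, the points of the diagonal, among which $z_0$ and $z_M$, do not contribute. \end{proof}

\subsection{Number of nodes}

We count the nodes with a Hilbert function argument, adapted from the computation of the Waring rank of monomials by Carlini, Catalisano and Geramita \cite{CCG}.

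\begin{theorem}\label{theolower}
Let $n\geq 2$ and $p\geq 1$. Any product formula of order $p$ in $n$ indeterminates, with real or complex coefficients, has length:
$$M\geq\frac{n}{2}\left(\left\lfloor\frac{(p+1)^2}{4}\right\rfloor+1\right).$$
\end{theorem}

\begin{proof} \textit{First step.} We assume that $n=2$, and we take $Z$ as in Lemma \ref{lemquad}.
Let $R_j$ be the space of restrictions to $Z$ of polynomials of degree $\leq j$, with $R_{-1}=0$.
As $x-y$ does not vanish on $Z$, the subspace $(x-y)R_{j-1}$ of $R_j$ has the same dimension as $R_{j-1}$.

Let $0\leq j\leq p-1$ and $m=\min(j,p-1-j)$. Let us show that $1,x,\ldots,x^m$ are linearly independent in $R_j/(x-y)R_{j-1}$.
Suppose that $g(x)=(x-y)h(x,y)$ on $Z$, with $\deg g\leq m$ and $\deg h\leq j-1$. Let $\overline{g}$ be obtained from $g$ by conjugating its coefficients.
The polynomials $\overline{g}g$ and $\overline{g}(x-y)h$ have degree $\leq p-1$ and agree on $Z$, and the second one vanishes on the diagonal.
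By (\ref{EQ7}), $\int_0^1|g(s)|^2ds=0$, so $g=0$.

Consequently, $\dim R_j-\dim R_{j-1}\geq\min(j+1,p-j)$, and:
$$M-1\geq|Z|\geq\dim R_{p-1}\geq\sum_{j=0}^{p-1}\min(j+1,p-j)=\left\lfloor\frac{(p+1)^2}{4}\right\rfloor.$$

\textit{Second step.} For any $n$, let $m_i$ be the number of factors involving $A_i$.
If $i<j$, we replace all the indeterminates except $A_i$ and $A_j$ by $0$, and the first step gives $m_i+m_j\geq\lfloor(p+1)^2/4\rfloor+1$.
The sum of the left sides over the $n(n-1)/2$ pairs is $(n-1)M$, which gives the result. \end{proof}

\textbf{Example.} For $n=2$ and $p=1,2,4$, the bound is $2$, $3$ and $7$.
It is attained by the Lie--Trotter formula, the Strang formula and the triple jump, respectively.

\end{document}
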